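\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\Av}{\mathsf A}
\newcommand{\tn}{\tilde\nu}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\vol}{\operatorname{vol}}

\title{Stationary measures of the rel foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rel foliation is stiff. On a stratum of translation surfaces with two singularities, every probability measure which is stationary for hyperbolic Brownian motion along the rel leaves is invariant under the foliation. The same holds in every stratum for smooth leafwise K\"ahler metrics dominating the Teichm\"uller metric. Under a logarithmic moment condition it holds for all leafwise K\"ahler metrics, including the flat one. In the principal strata of genus at least three we deduce a classification of the ergodic stationary measures. The proof combines Hodge theory with a convexity property of the information carried by a measure at small scales.
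\end{abstract}
\maketitle

\section{Introduction}

Let $\HH$ be a stratum of translation surfaces of genus $g\ge2$ and area one, with $k\ge 2$ singularities. Sliding the singularities around, without changing the holonomy of any closed curve, sweeps out the leaves of the \emph{rel foliation} of $\HH$. These leaves have complex dimension $k-1$. Hooper and Weiss \cite{HW} found that the leaf of an Arnoux--Yoccoz surface is dense in its stratum component, and yet contains a divergent straight ray. Much of the later work on rel has been guided by the hope for analogues of Ratner's theorems.

This paper concerns the measure-theoretic side of that program. The leaves can be very large: a typical leaf in $\HH(1,1)$ is conformally a hyperbolic plane with a discrete set removed \cite{McM2}. So there is no evident reason why averaging over a leaf should lead to a measure invariant under the foliation. Averaging by Brownian motion leads instead to \emph{stationary} measures, also known as harmonic measures \cite{Ga}, and for a general foliation these need not be invariant. We show that for rel they are. In the terminology of Furstenberg \cite{Fu}, the foliation is \emph{stiff}.

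Fix a Riemannian metric on the leaves, and let $(x_t)$ be the resulting leafwise Brownian motion. A probability measure $\nu$ is \emph{stationary} if $x_t$ has law $\nu$ for all $t$ whenever $x_0$ does. It is \emph{invariant} if in each foliation chart it is the integral of the volume measures of the plaques against a measure on the transversal. It is \emph{ergodic} if every Borel union of leaves is null or conull. Further definitions are in \S\ref{sec:basics}.

When $k=2$ the leaves are hyperbolic Riemann surfaces, so they carry a canonical metric.

\begin{thm}\label{thm:two}
Let $\HH$ be a stratum with two singularities, and give each rel leaf its hyperbolic metric. Then every stationary probability measure on $\HH$ is invariant.
\end{thm}

For general $k$ we allow any leafwise K\"ahler metric. We say that such a metric is \emph{of Teichm\"uller type} if it is smooth and the map to the Teichm\"uller space $\TT_{g,k}$, which records the complex structure and the singularities, is uniformly Lipschitz along leaves for the Teichm\"uller metric. The pullback of McMullen's K\"ahler metric \cite{McM1} is an example. A stationary measure is \emph{integrable} if the Kontsevich--Zorich cocycle along Brownian paths has a finite logarithmic moment; see \eqref{eq:integrable}.

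\begin{thm}\label{thm:all}
Let $\HH$ be any stratum with $k\geq 2$, equipped with a leafwise K\"ahler metric. Then every integrable stationary probability measure on $\HH$ is invariant. If the metric is of Teichm\"uller type, then every stationary probability measure is integrable, and hence invariant.
\end{thm}

The first assertion covers the flat metric on the leaves, for which the singularities perform independent planar Brownian motions. The second gives information about every individual leaf.

\begin{cor}\label{cor:limits}
Fix a metric of Teichm\"uller type. For every $x_0\in\HH$ and almost every Brownian path starting at $x_0$, every weak-$*$ limit point of $\frac1T\int_0^T\delta_{x_t}\,dt$, as $T\to\infty$, is an invariant measure of mass at most one.
\end{cor}

In the principal stratum, invariant measures can be identified with the help of \cite{CDF,Kap,Ra}. For a closed subgroup $\Lambda\subset\C$, let $\HH^\Lambda$ be the set of surfaces whose group of absolute periods lies in $\Lambda$ and meets every component of $\Lambda$.

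\begin{thm}\label{thm:principal}
Let $\HH=\HH(1,\dots,1)$ with $g\ge3$, and fix a metric of Teichm\"uller type. Then an ergodic stationary probability measure is either
\begin{enumerate}
\item the normalized volume on a closed leaf consisting of torus covers; or
\item a measure in the Lebesgue class of $\HH^\Lambda$, where $\Lambda\cong\R\times\Z$; or
\item a measure in the Lebesgue class of $\HH=\HH^{\C}$.
\end{enumerate}
In cases (2) and (3) there is at most one such measure for each $\Lambda$.
\end{thm}

We do not prove that the limits in Corollary \ref{cor:limits} have mass one, so we stop short of an equidistribution theorem. We also do not classify the invariant measures outside the principal strata.

\subsection{Related ideas and works}

\subsubsection{Rel leaves}
Ergodicity of rel in principal strata is due to McMullen \cite{McM2} for $g\le3$, and to Calsamiglia, Deroin and Francaviglia \cite{CDF} and Hamenst\"adt \cite{Ham} in general. The paper \cite{CDF} also classifies leaf closures there. In other strata, the dense leaves of \cite{HW} were followed by the results of Ygouf \cite{Yg}, Winsor \cite{Wi1}, and Chaika and Weiss \cite{CW}. Recently Winsor \cite{Wi2} classified leaf closures in connected strata, away from a proper subvariety. These works deal with closed sets, or with affine measures, rather than with arbitrary stationary measures.

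\subsubsection{Stiffness}
Stiffness of random walks on tori and homogeneous spaces was proved by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and by Benoist and Quint \cite{BQ}. For the action of $\SL_2(\R)$ on strata it is part of the theorem of Eskin and Mirzakhani \cite{EM}. In these results the steps are independent elements of a group. Rel is not a group action, and the law of a step, seen in $\Sp(2g,\Z)$, depends on the current surface. For foliations, strong general results on harmonic measures are known in the transversely conformal case \cite{DK,DNS}. The holonomy of rel both expands and contracts.

\subsubsection{Entropy and convexity}
Several ingredients of our argument have a history. The link between the mean of the logarithmic Radon--Nikodym cocycle, Lyapunov exponents and dimension goes back to Furstenberg and Ledrappier \cite{Le}. Averaging entropy over scales is a basic tool of Hochman and Shmerkin \cite{HS}. B\'enard and He \cite{BH} use submodularity to control the mass of thin boxes in the study of random walks. Subharmonicity of Hodge norms is familiar from the work of Kontsevich and Forni \cite{Fo}. Here submodularity and averaging are combined to produce a geodesically convex function on a symmetric space, and Hodge theory makes every such function subharmonic on the leaves. We use neither an exponential drift argument nor any information about Lyapunov exponents.

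\subsection{Outline of paper and proofs}
In \S\ref{sec:basics} we state a general result, Theorem \ref{thm:general}, on foliations with linear holonomy. A stationary measure has a harmonic density $h$ along the leaves. By Jensen's inequality the mean of $\log (h(x_1)/h(x_0))$ is negative unless the measure is invariant. We prove that this mean is non-negative.
\begin{itemize}
\item In \S\ref{sec:info} we blur a measure on a vector space by a small Gaussian, and ask how much information survives. After averaging over scales, the answer is a convex function of the shape of the Gaussian.
\item In \S\ref{sec:proof} we apply this in the directions transverse to the leaves, with the shape given by the Hodge norm. By stationarity the information has mean increment zero along a path. At small scales this increment is the increment of a convex function of the Hodge norm, minus that of a smoothed version of $\log h$. The first term has non-negative mean, and so the second does too.
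\item In \S\ref{sec:rel} we deduce the results stated above.
\end{itemize}

\section{Basics}\label{sec:basics}

\subsection{Euclidean norms}
Let $V$ be a real vector space of dimension $N$, and let $\PP$ be the symmetric space of Euclidean norms $|\cdot|_Q$ on $V$. For a basis $y_1,\dots,y_N$ of $V^*$, the norms $Q[t]$ given by
\begin{equation}\label{eq:flat}
|v|_{Q[t]}^2=\sum_i e^{2t_i}y_i(v)^2,\qquad t\in\R^N,
\end{equation}
form a flat in $\PP$, and every geodesic lies in such a flat. We normalize the $\GL(V)$-invariant Riemannian distance $d$ so that $t\mapsto Q[t]$ is an isometry. Then $|\cdot|_{Q'}\le e^{d(Q,Q')}|\cdot|_Q$. We write $Q^s$ for the norm $e^s|\cdot|_Q$, and $B_Q(v,r)\subset V$ for closed balls. The map $Q\mapsto Q^s$ is an isometry of $\PP$. We fix a base point $O\in\PP$.

\subsection{Foliations with linear holonomy}
Let $\Gamma\subset\GL(V)$ be a torsion-free discrete subgroup acting smoothly on a manifold $M$. Suppose that we have smooth equivariant maps
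\[
\xi:M\to V,\qquad M\to\PP,\quad x\mapsto Q_x,
\]
where $\xi$ has constant rank. Since $\Gamma$ acts freely and properly discontinuously on $\PP$, it does so on $M$. The components of the fibers of $\xi$ are the leaves of a foliation, which descends to $\Gamma\backslash M$.

A \emph{leafwise metric} is a $\Gamma$-invariant Riemannian metric on the leaves which is smooth on each leaf and Borel on $M$. Let $\vol_v$ be its volume measure on $\xi^{-1}(v)$. Let $p_t(x,y)$ be the minimal heat kernel of the leaves, $P_t$ the heat semigroup, and $(x_t)$ the Brownian motion. The kernel is symmetric, and is positive exactly when $x$ and $y$ lie in the same leaf.

A probability measure $\nu$ on $\Gamma\backslash M$ lifts to a $\Gamma$-invariant measure $\tn$ on $M$. Fix a Borel fundamental domain $\Omega\subset M$. In expectations involving $(x_t)$, the path runs in $M$ and $x_0$ has law $\tn|_\Omega$. If $\nu$ is stationary then almost every path is defined for all time, and $w(x_t)$ has the same law as $w(x_0)$ for any $\Gamma$-invariant Borel function $w$. We call $\nu$ \emph{integrable} if
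\begin{equation}\label{eq:integrable}
\E\sup_{0\le t\le1}d(Q_{x_0},Q_{x_t})<\infty .
\end{equation}

\begin{thm}\label{thm:general}
Suppose that $x\mapsto Q_x$ is a harmonic map on each leaf, and that $|\xi(x)|_{Q_x}$ is bounded on $M$. Then every integrable stationary probability measure on $\Gamma\backslash M$ is invariant.
\end{thm}

Harmonicity is used only through the chain rule
\begin{equation}\label{eq:chain}
\Delta (F\circ Q)=\operatorname{tr}\operatorname{Hess}F(dQ,dQ)\qquad\text{for }F\in C^\infty(\PP),
\end{equation}
in which $\Delta$ and the trace are taken along the leaves.

\begin{lem}\label{lem:drift}
Suppose that $x\mapsto Q_x$ is harmonic on each leaf, and let $\nu$ be stationary.
\begin{enumerate}
\item If $x\mapsto Q_x$ is uniformly Lipschitz along leaves, then $\nu$ is integrable.
\item If $\nu$ is integrable, then for almost every $x_0$ and every convex Lipschitz function $F$ on $\PP$ we have $\E\,[F(Q_{x_1})\mid x_0]\ge F(Q_{x_0})$.
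\end{enumerate}
\end{lem}

\begin{proof}
(1) The space $\PP$ is a Hadamard manifold of bounded curvature. So $F=(1+d(Q_{x_0},\cdot)^2)^{1/2}$ is smooth, and its gradient and Hessian are bounded independently of $x_0$. By \eqref{eq:chain} and It\^o's formula, $F(Q_{x_t})$ has bounded drift and its quadratic variation grows at a bounded rate. Doob's inequality gives \eqref{eq:integrable}.

(2) If $F$ is smooth, then $F(Q_{x_t})$ is a local submartingale by \eqref{eq:chain}. For almost every $x_0$ it is dominated on $[0,1]$ by an integrable variable, because of \eqref{eq:integrable}, so it is a submartingale. In general, average the translates of $F$ against a smooth approximate identity on $\GL(V)$. This gives smooth convex functions with the same Lipschitz bound which converge to $F$, and dominated convergence applies.
\end{proof}

\subsection{Strata, rel and the Hodge norm}\label{subsec:strata}
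We do not label the singularities. Let $S$ be a closed oriented surface of genus $g$. Let $M$ be the manifold of surfaces $(X,\omega)\in\HH$ equipped with a symplectic isomorphism $H^1(X;\Z)\cong H^1(S;\Z)$, so that $\HH=\Sp(2g,\Z)\backslash M$. Put $V=H^1(S;\C)$, viewed as a real vector space, and $\xi(X,\omega)=[\omega]$. Period coordinates show that $\xi$ is a submersion to the hypersurface
\[
\VV=\{a+ib: a,b\in H^1(S;\R),\ a\smile b=1\}.
\]
The components of its fibers are the rel leaves, and they are complex manifolds. Let $Q_x$ be the Hodge norm on $V=H^1(S;\R)^2$. Then $|\xi(x)|_{Q_x}^2$ is twice the area, hence constant.

The map $x\mapsto Q_x$ is the composition of the Jacobian map to Siegel space with a totally geodesic embedding of Siegel space in $\PP$. The Jacobian map is holomorphic on leaves, and holomorphic maps between K\"ahler manifolds are harmonic. Thus $x\mapsto Q_x$ is harmonic on leaves for every leafwise K\"ahler metric.

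The hypotheses of Theorem \ref{thm:general} therefore hold, with $\Gamma$ the congruence subgroup of level three in $\Sp(2g,\Z)$. Metrics and measures on the orbifold $\HH$ are understood through their lifts to the finite manifold cover $\Gamma\backslash M$.

\section{Information at small scales}\label{sec:info}

No dynamics appears in this section. For $Q\in\PP$, let $\eta_Q$ be a Gaussian vector in $V$ with density proportional to $\exp(-|\cdot|_Q^2/2)$. For a probability measure $\mu$ on $V$ define
\[
G_\mu(Q,y)=\int e^{-|y-v'|_Q^2/2}\,d\mu(v'),\qquad
i_\mu(Q,v)=-\E\log G_\mu(Q,v+\eta_Q)\ \ge0 .
\]
The function $i_\mu(Q,v)$ is a smoothed form of $-\log\mu(B_Q(v,1))$.

\subsection{Changing the norm and the measure}

\begin{lem}\label{lem:compare}
The function $i_\mu$ is locally bounded, and
\[
i_\mu(Q,v)\le N+1-\log\mu(B_Q(v,1)).
\]
If $\mu'\ge e^{-a}\mu$ and $|\cdot|_{Q'}\le\frac12|\cdot|_Q$, then $i_{\mu'}(Q',v)\le i_\mu(Q,v)+a+N$.
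\end{lem}

\begin{proof}
All three assertions follow from
\[
-\log\int e^{-|v-v'|_Q^2/4}\,d\mu(v')\ \le\ i_\mu(Q,v)\ \le\ N-\log\int e^{-|v-v'|_Q^2}\,d\mu(v').
\]
For the upper bound, use $|u+\eta|^2/2\le|u|^2+|\eta|^2$ and $\E|\eta_Q|_Q^2=N$. For the lower bound, use Jensen's inequality and $\E\, e^{-|u+\eta_Q|_Q^2/2}=2^{-N/2}e^{-|u|_Q^2/4}$.
\end{proof}

For a Borel set $A$ with $m(A)>0$, we write $m_A$ for the normalized restriction of $m$ to $A$.

\begin{lem}\label{lem:density}
Fix $Q\in\PP$ and a probability measure $m$ on $V$. Let $\psi m$ be a probability measure with $\log\psi$ bounded, and let $m(A)>0$. Then the quantities
\begin{gather*}
\int\big|i_{\psi m}(Q^s,v)-i_m(Q^s,v)+\log\psi(v)\big|\,dm(v),\\
\int_A\big|i_{m_A}(Q^s,v)-i_m(Q^s,v)-\log m(A)\big|\,dm(v)
\end{gather*}
are bounded in $s$ and tend to zero as $s\to\infty$.
\end{lem}

\begin{proof}
Let $X$ have law $m$, and put $Y_s=X+e^{-s}\eta_Q$, with $\eta_Q$ independent of $X$. For any bounded Borel function $f$ we have $\E[f(X)\mid Y_s]\to f(X)$ in $L^1$. Indeed, the $L^1$ distance is at most $2\E|f(X)-f(Y_s)|$, which tends to zero if $f$ is continuous. The general case follows by approximation in $L^1(m)$.

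By Bayes' formula,
\[
G_{\psi m}(Q^s,Y_s)/G_m(Q^s,Y_s)=\E[\psi(X)\mid Y_s].
\]
So the first quantity is at most $\E\big|\log\E[\psi(X)\mid Y_s]-\log\psi(X)\big|$. This is bounded and tends to zero, since $\log$ is Lipschitz on an interval containing the range of $\psi$.

Now put $\pi_s=\E[1_A(X)\mid Y_s]$. In the same way, the second quantity equals $\E[-1_A(X)\log\pi_s]=\E[-\pi_s\log\pi_s]$. It tends to zero because $\pi_s\to1_A(X)$ in probability.
\end{proof}

\subsection{Convexity}
Suppose that $\mu$ has compact support, and put
\[
I_\mu(Q)=\int i_\mu(Q,v)\,d\mu(v)-\frac N2 .
\]
Let $X$ have law $\mu$ and be independent of $\eta_Q$. The density of $X+\eta_Q$ is proportional to $G_\mu(Q,\cdot)$. Writing $\mathsf h$ for differential entropy, we find
\[
I_\mu(Q)=\mathsf h(X+\eta_Q)-\mathsf h(\eta_Q)=I(X;X+\eta_Q),
\]
the mutual information between $X$ and its noisy observation.

An \emph{averaging sequence} is a sequence of operators $\Av_n$ on functions $f(s)$, such that $\Av_nf$ is a finite convex combination of the means $\frac1R\int_0^Rf(s)\,ds$ with integers $R\ge n$. The coefficients do not depend on $f$.

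\begin{prop}\label{prop:convex}
Let $\mu$ have compact support and let $(\Av_n)$ be an averaging sequence. Then a subsequence of the functions
\[
J_n(Q)=\Av_n\big[I_\mu(Q^s)-I_\mu(O^s)\big]
\]
converges locally uniformly to a convex $N$-Lipschitz function $J$ on $\PP$.
\end{prop}

\begin{proof}
Adding independent noise decreases mutual information and increases differential entropy. Hence $I_\mu$ is monotone in the norm. Also, for $c\ge0$,
\[
I_\mu(Q^c)-I_\mu(Q)\le\mathsf h(\eta_Q)-\mathsf h(\eta_{Q^c})=Nc .
\]
It follows that $I_\mu$ is $N$-Lipschitz, and so is each $J_n$. As $J_n(O)=0$, a subsequence converges locally uniformly to an $N$-Lipschitz function $J$.

The function $s\mapsto I_\mu(Q^s)-I_\mu(O^s)$ is bounded, so shifting $s$ by a constant changes its $\Av_n$-average by $O(1/n)$. Therefore
\begin{equation}\label{eq:shift}
J(Q^c)=J(Q)+J(O^c)\qquad\text{for all }Q\in\PP,\ c\in\R .
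\end{equation}

Now fix a flat \eqref{eq:flat}. We claim that $I_\mu$ is submodular on it:
\begin{equation}\label{eq:submodular}
I_\mu(Q[t\vee t'])-I_\mu(Q[t'])\le I_\mu(Q[t])-I_\mu(Q[t\wedge t']).
\end{equation}
Here $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum.

Let $\beta_1,\dots,\beta_N$ be standard real Brownian motions, independent of each other and of $X$, and put $Y_i(\tau)=\tau y_i(X)+\beta_i(\tau)$. Suppose that we observe each $Y_i$ on $[0,e^{2t_i}]$. The values $e^{-2t_i}Y_i(e^{2t_i})$ form a sufficient statistic for $X$, and they are the coordinates of a copy of $X+\eta_{Q[t]}$. So the information gained about $X$ is $I_\mu(Q[t])$.

Let $Z$ be the observation corresponding to $t\wedge t'$. Let $D$ and $D'$ be the further increments of the $Y_i$ needed to reach $t$ and $t'$ respectively. They involve disjoint sets of indices, so $Z,D,D'$ are conditionally independent given $X$. By the chain rule,
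\[
I(X;D\mid Z)=I(X,D';D\mid Z)\ge I(X;D\mid Z,D').
\]
This is \eqref{eq:submodular}.

Submodularity is preserved by translations, averages and limits. Hence $j(t)=J(Q[t])$ is submodular. By \eqref{eq:shift}, the difference $j(t+(c,\dots,c))-j(t)$ does not depend on $t$. Both properties survive convolution with a smooth non-negative bump function, so in proving that $j$ is convex we may assume that it is smooth. The first property then says that $\partial_p\partial_qj\le0$ for $p\ne q$. The second says that $\sum_q\partial_p\partial_qj=0$ for each $p$. Thus, for all $a\in\R^N$,
\[
\sum_{p,q}a_pa_q\,\partial_p\partial_qj=\sum_{p<q}(-\partial_p\partial_qj)(a_p-a_q)^2\ge0 .
\]
So $J$ is convex on every flat, and hence along every geodesic.
\end{proof}

\section{Stationary measures are invariant}\label{sec:proof}

In this section we prove Theorem \ref{thm:general}. Let $\nu$ be an integrable stationary probability measure. After rescaling $\xi$ we may assume that $|\xi(x)|_{Q_x}\le1$. The letter $C$ denotes constants depending only on $N$.

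\subsection{Transverse measures and leafwise densities}
The measure $\xi_*\tn$ is usually not locally finite. We replace it by an equivariant family of probability measures indexed by $\PP$. This lets us avoid foliation charts, whose size we cannot control.

Balls in $\PP$ have at most exponential volume growth. So there is $\kappa=\kappa(N)$ such that
\begin{equation}\label{eq:sum}
\sup_{Q'\in\PP}\ \sum_{Q\in\mathcal N}e^{-\kappa d(Q,Q')}<\infty
\end{equation}
for every uniformly separated set $\mathcal N\subset\PP$. Orbits of $\Gamma$ are uniformly separated, and therefore
\[
c(Q):=\int_Me^{-\kappa d(Q,Q_y)}\,d\tn(y)=\int_\Omega\sum_{\gamma\in\Gamma}e^{-\kappa d(\gamma Q,Q_y)}\,d\tn(y)<\infty .
\]
Let $\mu_Q$ be the image under $\xi$ of the probability measure $c(Q)^{-1}e^{-\kappa d(Q,Q_y)}\,d\tn(y)$. Then
\begin{equation}\label{eq:family}
\gamma_*\mu_Q=\mu_{\gamma Q},\qquad \mu_{Q'}\ge e^{-2\kappa d(Q,Q')}\mu_Q .
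\end{equation}

Put $m=\mu_O$, and disintegrate $\tn=\int\tn_v\,dm(v)$, with $\tn_v$ a locally finite measure on $\xi^{-1}(v)$. The density of $\mu_Q$ with respect to $m$ is
\[
\varphi(Q,v)=c(Q)^{-1}\int e^{-\kappa d(Q,Q_y)}\,d\tn_v(y).
\]
For almost every $v$, the function $\log\varphi(\cdot,v)$ is $2\kappa$-Lipschitz and vanishes at $O$.

Brownian motion preserves $\xi$. So the restriction of $\tn$ to $\xi^{-1}(A)$ is $P_1$-invariant for every Borel set $A$, and hence $\tn_vP_1=\tn_v$ for almost every $v$. Define
\[
h(y)=\int p_1(x,y)\,d\tn_{\xi(y)}(x).
\]
For almost every $v$ we then have $\tn_v=h\vol_v$. By the symmetry of $p_1$, we also have $P_1h=h$ on $\xi^{-1}(v)$. In particular $0<h<\infty$ almost everywhere, and
\begin{equation}\label{eq:martingale}
\E\,\frac{h(x_1)}{h(x_0)}=1 .
\end{equation}
By uniqueness of disintegration, $\gamma_*\tn_v$ is a positive multiple of $\tn_{\gamma v}$ for almost every $v$. The functions $h$ and $\varphi$ transform by this same factor. So
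\begin{equation}\label{eq:w}
w(x)=\log h(x)-\log\varphi(Q_x,\xi(x))
\end{equation}
is finite and $\Gamma$-invariant almost everywhere.

\subsection{A bound which is uniform in the scale}

\begin{lem}\label{lem:balls}
There is a $\Gamma$-invariant function $W\ge0$, integrable on $\Omega$, such that for all $x\in M$ and $s\ge0$,
\[
i_{\mu_{Q_x}}(Q_x^s,\xi(x))\le C(1+s)+W(x).
\]
\end{lem}

\begin{proof}
For $0<r\le1$ let $b_r(x)=\mu_{Q_x}(B_{Q_x}(\xi(x),r))$. This function is $\Gamma$-invariant. We claim that
\begin{equation}\label{eq:balls}
\int_\Omega b_r^{-1}\,d\tn\le Cr^{-N}.
\end{equation}
Choose a maximal $\frac12$-separated set $\{Q_j\}\subset\PP$, and a Borel partition of $\PP$ into sets $\PP_j$ lying within distance $\frac12$ of $Q_j$. If $Q_x\in\PP_j$ then $\xi(x)\in B_{Q_j}(0,e)$. Cut this ball into at most $Cr^{-N}$ Borel sets of $Q_j$-diameter at most $r/e$. Pulling back by $\xi$, we obtain a partition of $M_j=\{x:Q_x\in\PP_j\}$. If $x$ lies in a piece $D$ of this partition, then $c(Q_x)b_r(x)\ge e^{-\kappa}\tn(D)$. Hence
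\[
\int_{M_j}\frac{d\tn(x)}{c(Q_x)b_r(x)}\le Cr^{-N}.
\]

Both $\Omega\times M$ and $M\times\Omega$ are fundamental domains for the diagonal action of $\Gamma$ on $M\times M$. Using the definition of $c(Q_x)$, we get
\begin{align*}
\int_\Omega b_r^{-1}\,d\tn
&=\int_{x\in\Omega}\int_{y\in M}\frac{e^{-\kappa d(Q_x,Q_y)}}{c(Q_x)b_r(x)}\,d\tn(y)\,d\tn(x)\\
&=\int_{y\in\Omega}\int_{x\in M}\frac{e^{-\kappa d(Q_x,Q_y)}}{c(Q_x)b_r(x)}\,d\tn(x)\,d\tn(y)\\
&\le Cr^{-N}\sup_y\sum_je^{-\kappa d(Q_j,Q_y)}.
\end{align*}
By \eqref{eq:sum} this proves \eqref{eq:balls}.

Now put
\[
W(x)=\log\sum_{n\ge0}e^{-(N+1)n}\,b_{e^{-n}}(x)^{-1}.
\]
Then $W\ge 0$, and $e^W$ is integrable on $\Omega$ by \eqref{eq:balls}. Taking $n=\lceil s\rceil$ gives $-\log b_{e^{-s}}(x)\le(N+1)(s+1)+W(x)$. The first inequality of Lemma \ref{lem:compare} completes the proof.
\end{proof}

For integers $R\ge1$ define
\[
u_R(Q,v)=\frac1R\int_0^Ri_{\mu_Q}(Q^s,v)\,ds .
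\]
By \eqref{eq:family} this is a $\Gamma$-invariant function on $\PP\times V$. It may grow linearly in $R$, but its increments do not.

\begin{lem}\label{lem:dominate}
For all $x\in M$, $Q\in\PP$ and $R\ge1$,
\[
\big|u_R(Q,\xi(x))-u_R(Q_x,\xi(x))\big|\le C\big(1+d(Q,Q_x)\big)+W(x).
\]
\end{lem}

\begin{proof}
Put $D=1+d(Q,Q_x)$ and $f(s)=i_{\mu_{Q_x}}(Q_x^s,\xi(x))$. By Lemma \ref{lem:compare} and \eqref{eq:family},
\[
f(s-D)-CD\le i_{\mu_Q}(Q^s,\xi(x))\le f(s+D)+CD\qquad\text{for all }s\in\R .
\]
Since $f\ge0$ on $\R$, each of the differences $\int_D^{R+D}f-\int_0^Rf$ and $\int_0^Rf-\int_{-D}^{R-D}f$ is at most $\min(R,D)\sup_{[0,R+D]}f$. By Lemma \ref{lem:balls} this is at most
\[
\min(R,D)\big(C(1+R+D)+W(x)\big)\le R\big(3CD+W(x)\big).
\]
Dividing by $R$ gives the result.
\end{proof}

\subsection{The convex function of a leaf}
Choose a countable dense set $\DD\subset\PP$ which contains $O$, is $\Gamma$-invariant, and is closed under taking midpoints.

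\begin{prop}\label{prop:F}
There are an averaging sequence $(\Av_n)$ and a Borel function $F$ on $\PP\times V$ with the following properties, for $m$-almost every $v$. The function $F(\cdot,v)$ is convex and $N$-Lipschitz, and for all $Q\in\DD$,
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\Av_n\big[i_{\mu_Q}(Q^s,v)-i_m(O^s,v)\big]=F(Q,v)-\log\varphi(Q,v).
\end{equation}
\end{prop}

\begin{proof}
Put $K(Q,v)=\sup_R|u_R(Q,v)-u_R(O,v)|$. By Lemma \ref{lem:dominate} this is finite whenever $v=\xi(x)$ with $W(x)<\infty$, and so for $m$-almost every $v$. Give $\DD$ a probability measure of full support. The functions
\[
(Q,v)\mapsto\frac{u_R(Q,v)-u_R(O,v)}{1+K(Q,v)}
\]
are bounded in $L^2(\DD\times V)$, so a subsequence converges weakly. By Mazur's lemma, suitable convex combinations of its tails converge in norm. Along a further subsequence they converge almost everywhere. This gives an averaging sequence for which the limit in \eqref{eq:limit} exists almost everywhere. We use \eqref{eq:limit} to define $F$ on $\DD\times V$.

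Fix $Q',Q''\in\DD$, with midpoint $\bar Q$. Let $A\subset V$ be a bounded Borel set with $m(A)>0$, on which $K(Q',\cdot)$, $K(Q'',\cdot)$ and $K(\bar Q,\cdot)$ are bounded. For $Q\in\{Q',Q'',\bar Q\}$, bounded convergence and Lemma \ref{lem:density} give
\begin{align*}
\int F(Q,v)\,dm_A
&=\lim_n\Av_n\int\big[i_{\mu_Q}(Q^s,v)+\log\varphi(Q,v)-i_m(O^s,v)\big]\,dm_A\\
&=\lim_n\Av_n\int\big[i_m(Q^s,v)-i_m(O^s,v)\big]\,dm_A\\
&=\lim_n\Av_n\big[I_{m_A}(Q^s)-I_{m_A}(O^s)\big].
\end{align*}
By Proposition \ref{prop:convex}, the inequalities
\begin{gather*}
F(Q',v)-F(Q'',v)\le N\,d(Q',Q''),\\
2F(\bar Q,v)\le F(Q',v)+F(Q'',v)
\end{gather*}
hold after integration over $A$. Every Borel set of positive measure contains such a set $A$, so they hold for almost every $v$.

As $\DD$ is countable, for almost every $v$ they hold for all $Q',Q''\in\DD$. For such $v$, the function $F(\cdot,v)$ extends by continuity to a convex $N$-Lipschitz function on $\PP$.
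\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Write $v=\xi(x_0)=\xi(x_1)$. The law of $v$ is absolutely continuous with respect to $m$. Put $U=F-\log\varphi$, so that $U(\cdot,v)$ is $(N+2\kappa)$-Lipschitz almost surely.

Let $0<\varepsilon\le1$. Since $\Gamma$ acts freely and properly discontinuously on $\PP$, there is a Borel equivariant map $\rho:\PP\to\DD$ which moves points by at most $\varepsilon$. The function $x\mapsto u_R(\rho Q_x,\xi(x))$ is $\Gamma$-invariant. It is integrable on $\Omega$ by Lemmas \ref{lem:balls} and \ref{lem:dominate}. So by stationarity,
\[
\E\big[u_R(\rho Q_{x_1},v)-u_R(\rho Q_{x_0},v)\big]=0\qquad\text{for every }R.
\]
By Lemma \ref{lem:dominate}, applied twice with $x=x_0$, the integrand is bounded in absolute value by $C(1+d(Q_{x_0},Q_{x_1}))+2W(x_0)$. This bound is integrable and independent of $R$. Take the convex combinations defining $\Av_n$, and let $n\to\infty$. By \eqref{eq:limit} and dominated convergence,
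\[
\E\big[U(\rho Q_{x_1},v)-U(\rho Q_{x_0},v)\big]=0 .
\]
Letting $\varepsilon\to0$ removes $\rho$. Thus
\begin{equation}\label{eq:key}
\E\log\frac{\varphi(Q_{x_1},v)}{\varphi(Q_{x_0},v)}=\E\big[F(Q_{x_1},v)-F(Q_{x_0},v)\big]\ge0 .
\end{equation}
The inequality is Lemma \ref{lem:drift}(2), which applies because $v$ is determined by $x_0$.

By \eqref{eq:w},
\[
\log\frac{h(x_1)}{h(x_0)}=\log\frac{\varphi(Q_{x_1},v)}{\varphi(Q_{x_0},v)}+w(x_1)-w(x_0).
\]
The first term on the right is integrable by \eqref{eq:integrable}. The positive part of the left side is integrable by \eqref{eq:martingale}. Hence the positive part of $w(x_1)-w(x_0)$ is integrable.

Let $w_n$ be the truncation of $w$ to $[-n,n]$. By stationarity, the positive and negative parts of $w_n(x_1)-w_n(x_0)$ have equal means. They increase to the positive and negative parts of $w(x_1)-w(x_0)$. So $w(x_1)-w(x_0)$ is integrable, with mean zero. Now \eqref{eq:key} and \eqref{eq:martingale} give
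\[
\E\log\frac{h(x_1)}{h(x_0)}\ \ge\ 0\ =\ \log\E\,\frac{h(x_1)}{h(x_0)} .
\]
By strict concavity of the logarithm, $h(x_1)=h(x_0)$ almost surely.

The heat kernel is positive on each leaf. So for $\tn$-almost every $x$ we have $h=h(x)$ almost everywhere on the leaf of $x$. That is, for almost every $v$, the measure $\tn_v$ is a constant multiple of the volume on each leaf in $\xi^{-1}(v)$. This says that $\nu$ is invariant.
\end{proof}

\section{Consequences for rel}\label{sec:rel}

\subsection{Stiffness in all strata}

\begin{proof}[Proof of Theorems \ref{thm:two} and \ref{thm:all}]
The first assertion of Theorem \ref{thm:all} follows from Theorem \ref{thm:general} and \S\ref{subsec:strata}. By Lemma \ref{lem:drift}(1), it remains to check that the Jacobian map is uniformly Lipschitz along leaves, for metrics of Teichm\"uller type and for the hyperbolic metric.

Holomorphic maps do not increase Kobayashi metrics, and the Kobayashi metric of Siegel space is comparable to its symmetric metric. The Teichm\"uller metric dominates the Kobayashi metric of $\TT_{g,k}$; indeed they agree, by Royden's theorem. This settles metrics of Teichm\"uller type.

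The marked stratum, with no restriction on area, is a $\C^*$-bundle over a closed submanifold of $\TT_{g,k}$. Scaling changes absolute periods, so the universal cover of a rel leaf immerses holomorphically in the bounded domain $\TT_{g,k}$. When $k=2$ the leaves are therefore hyperbolic Riemann surfaces. Their hyperbolic metric is K\"ahler, and up to normalization it is their Kobayashi metric. This settles the second case.
\end{proof}

\begin{remark}
The proof uses only that the absolute period map has constant rank, and that the Jacobian map is holomorphic on its fibers. So it also applies to the isoperiodic foliation of the whole Hodge bundle, and to the rel foliation of any $\SL_2(\R)$-orbit closure.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:limits}]
We first check that Brownian paths are defined for all time. The Bers coordinates centered at a point of $\TT_{g,k}$ are uniformly bi-Lipschitz on a Teichm\"uller ball of fixed radius. Along a leaf they are holomorphic, hence harmonic, and they have bounded gradient. The preimage of a closed ball in the marked area-one stratum is compact. So there is $c>0$ such that, from any starting point, with probability at least $\frac12$ the path survives and stays over this ball for time $c$. By the strong Markov property the lifetime is almost surely infinite.

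Let $f$ be smooth and compactly supported. By It\^o's formula and the strong law for martingales, $\frac1T\int_0^T\Delta f(x_t)\,dt\to0$ almost surely. By separability, almost surely this holds for all such $f$. Hence any limit point $\nu$ satisfies $\int\Delta f\,d\nu=0$ for all $f$. We may assume that $\nu\neq0$.

Multiplying $f$ by functions of $\xi$, we see that almost every conditional measure $\tn_v$ is a weak solution of the Laplace equation on $\xi^{-1}(v)$. By Weyl's lemma it has a non-negative harmonic density $h$. Such a function satisfies $P_th\le h$, so $\nu P_t\le\nu$. These two measures have the same mass, since paths do not explode, so they are equal. Thus $\nu$ is a multiple of a stationary probability measure, and Theorem \ref{thm:all} applies.
\end{proof}

\subsection{The principal stratum}
Now let $\HH=\HH(1,\dots,1)$ with $g\ge3$. Put $G=\Sp(2g,\R)$, $H=\Sp(2g-2,\R)$ and $\Gamma=\Sp(2g,\Z)$, so that $\VV\cong G/H$. We use three known results.

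\begin{enumerate}
\item[(a)] (Calsamiglia, Deroin and Francaviglia \cite{CDF}.) If the periods of $v\in\VV$ do not form a discrete group, then the homologically marked holomorphic $1$-forms with class $v$ form a connected complex manifold. Forms with a multiple zero lie in a proper analytic subset of it, so $\xi^{-1}(v)\subset M$ is connected.
\item[(b)] (Kapovich \cite{Kap}; see also \cite{CDF,Wi2}.) Let $\Lambda$ be the closure of the group of periods of $v\in\VV$. Then $\overline{\Gamma v}$ is the set $\VV^\Lambda$ of classes in $\VV$ whose periods lie in $\Lambda$ and meet each of its components.
\item[(c)] (Ratner \cite{Ra}; see also \cite{DM}.) The closure of an $H$-orbit in $\Gamma\backslash G$ is a connected homogeneous space of finite volume. So is the closure of an orbit $\Gamma aU$ of a one-parameter unipotent subgroup $U$, and such an orbit equidistributes in its closure. This closure has the form $\Gamma La$, where $aUa^{-1}\subset L$ and $L$ belongs to a fixed countable family of closed connected subgroups.
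\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:principal}]
Let $\nu$ be ergodic and stationary. By Theorem \ref{thm:all} it is invariant. The closure of the group of absolute periods is constant on leaves, hence almost everywhere constant.

Suppose that it is a lattice. The classes with periods in this lattice form a discrete subset of $V$. So $\nu$ is carried by countably many closed leaves of torus covers, and by ergodicity we are in case (1).

Otherwise almost every fiber of $\xi$ is connected, by (a). Invariance then gives $\tn=\int\vol_v\,dm'(v)$, where $m'$ is a $\sigma$-finite, $\Gamma$-invariant and ergodic measure on $\VV$. A foliation chart around a point of the support of $\tn$ shows that some open set has finite positive $m'$-measure. By the usual duality, $m'$ corresponds to a $\sigma$-finite, $H$-invariant and ergodic measure $\lambda$ on $\Gamma\backslash G$, which also gives finite positive mass to some open set. By ergodicity, $\lambda$-almost every point has the same $H$-orbit closure $Y$. Let $\lambda_Y$ be the homogeneous probability measure on $Y$.

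Fix a nontrivial one-parameter unipotent subgroup $U\subset H$, and a point $\Gamma a$ whose $H$-orbit is dense in $Y$. We claim that $\Gamma ahU$ equidistributes in $Y$ for almost every $h\in H$. If not, then by (c) there is a subgroup $L$, with $\Gamma L$ closed and $\dim L<\dim Y$, such that $hUh^{-1}\subset a^{-1}La$ for a set of $h$ of positive measure. By analyticity this holds for all $h\in H$. The conjugates of $U$ generate $H$, so $\Gamma aH\subset\Gamma La$, a contradiction. By Fubini's theorem, the $U$-orbit of $\lambda$-almost every point equidistributes in $Y$.

Choose a compactly supported continuous $f\ge0$ with $0<\int f\,d\lambda<\infty$. Then $\int f\,d\lambda_Y>0$. Fatou's lemma, applied to the $U$-averages of $f$, gives $\lambda(Y)\int f\,d\lambda_Y\le\int f\,d\lambda$. So $\lambda$ is finite. Dominated convergence now shows that $\lambda$ is a multiple of $\lambda_Y$.

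The set $Y$ corresponds to the closure of a $\Gamma$-orbit in $\VV$. By (b) this closure is $\VV^\Lambda$, with $\Lambda=\C$ or $\Lambda\cong\R\times\Z$. Thus $m'$ is in the Lebesgue class of $\VV^\Lambda$, and up to a scalar it is determined by $\Lambda$. Since $\xi$ is a submersion, $\nu$ is as in (2) or (3), and it is determined by $\Lambda$.
\end{proof}

\begin{thebibliography}{BFLM}

\bibitem[BH]{BH} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint (2024).

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).

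\bibitem[CDF]{CDF} G. Calsamiglia, B. Deroin and S. Francaviglia, \emph{A transfer principle: from periods to isoperiodic foliations}, Geom. Funct. Anal. 33 (2023).

\bibitem[CW]{CW} J. Chaika and B. Weiss, \emph{On the ergodic theory of the real Rel foliation}, Forum Math. Pi 12 (2024).

\bibitem[DM]{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).

\bibitem[DK]{DK} B. Deroin and V. Kleptsyn, \emph{Random conformal dynamical systems}, Geom. Funct. Anal. 17 (2007).

\bibitem[DNS]{DNS} T.-C. Dinh, V.-A. Nguy\^en and N. Sibony, \emph{Unique ergodicity for foliations on compact K\"ahler surfaces}, Duke Math. J. 171 (2022).

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[Fo]{Fo} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

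\bibitem[Fu]{Fu} H. Furstenberg, \emph{Stiffness of group actions}, in Lie groups and ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res. (1998).

\bibitem[Ga]{Ga} L. Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. 51 (1983).

\bibitem[Ham]{Ham} U. Hamenst\"adt, \emph{Ergodicity of the absolute period foliation}, Israel J. Math. 225 (2018).

\bibitem[HS]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem[HW]{HW} W. P. Hooper and B. Weiss, \emph{Rel leaves of the Arnoux--Yoccoz surfaces}, with an appendix by L. Bary-Soroker, M. Shusterman and U. Zannier, Selecta Math. 24 (2018); arXiv:1508.05363.

\bibitem[Kap]{Kap} M. Kapovich, \emph{Periods of abelian differentials and dynamics}, Contemp. Math. 744 (2020).

\bibitem[Le]{Le} F. Ledrappier, \emph{Quelques propri\'et\'es des exposants caract\'eristiques}, Lecture Notes in Math. 1097 (1984).

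\bibitem[McM1]{McM1} C. T. McMullen, \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic}, Ann. of Math. 151 (2000).

\bibitem[McM2]{McM2} C. T. McMullen, \emph{Moduli spaces of isoperiodic forms on Riemann surfaces}, Duke Math. J. 163 (2014).

\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Wi1]{Wi1} K. Winsor, \emph{Dynamics of the absolute period foliation of a stratum of holomorphic 1-forms}, arXiv:2109.12669.

\bibitem[Wi2]{Wi2} K. Winsor, \emph{Isoperiodic forms and invariant subvarieties of connected strata}, arXiv:2606.01587.

\bibitem[Yg]{Yg} F. Ygouf, \emph{Isoperiodic dynamics in rank 1 affine invariant orbifolds}, arXiv:2101.01436.

\end{thebibliography}
\end{document}
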